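\documentclass{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\holim}{holim}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\W{\mathcal W}
\def\K{\mathcal K}
\def\p{\partial}
\def\sm{\setminus}

\begin{document}

\title[Removing double points in dimension four]{Removing double points of surfaces and $2$-complexes in $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite $2$-complex in which some pairs of disjoint simplices are marked. We prove that a map of $K$ to a smooth $4$-manifold $X$ can be deformed so that the simplices of every marked pair have disjoint images if and only if the corresponding coherent system of maps to the configuration spaces of $X$ exists.

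This gives a complete homotopy-theoretic criterion for pulling apart any number of surfaces in any $4$-manifold. It also gives a complete criterion for almost embedding a $2$-complex in $\R^4$, where the van Kampen obstruction is known to be incomplete. We show by examples that the criterion cannot be replaced by pairwise intersection numbers, even in closed simply connected manifolds, and that in general it cannot be replaced by an algorithm.
\end{abstract}

\maketitle

\section{Basic definitions and main results}

Throughout, $X$ is a connected smooth $4$-manifold, not necessarily compact or orientable. If it has a boundary, we work in its interior. For a finite set $S$, let $\Conf_S(X)$ be the space of injections $S\to X$. The cone on $Y$ is $CY=Y\times[0,1]/Y\times0$, with $Y=Y\times1$, and $C\emptyset$ is a point. An \emph{equivalence} is a weak homotopy equivalence.

Given two maps of closed $n$-manifolds to a $2n$-manifold, Chernov's garland bracket \cite{Ch} records each of their intersection points by its sign and by the homotopy class of the two manifolds joined at that point. For two non-homotopic loops on a surface, this count gives the minimal number of intersection points \cite{CC}. For $n\ge3$, intersection points are controlled by the Whitney trick \cite{HQ}. For $n=2$, pairwise counts do not even decide whether three spheres can be made disjoint \cite{Ma}.

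It is suggested in \cite{Ch} that one should look for higher invariants, and compare the garland invariants with those that Koschorke \cite{Ko} obtains from configuration spaces. We show that for $n=2$ configuration spaces contain the complete obstruction to removing intersections.

\begin{defin}[disjointness relations]
Let $K$ be a finite simplicial complex of dimension at most $2$. A \emph{disjointness relation} is a symmetric relation $\perp$ on the simplices of $K$ such that $\sigma\perp\tau$ implies $\sigma\cap\tau=\emptyset$ and $\sigma'\perp\tau$ for every face $\sigma'$ of $\sigma$. For points, we write $t\perp t'$ if $t\in\sigma$ and $t'\in\tau$ for some $\sigma\perp\tau$. A \emph{$\perp$-map} is a continuous map $f:K\to X$ with $f(t)\ne f(t')$ whenever $t\perp t'$. A \emph{clique} is a possibly empty set of pairwise $\perp$ simplices.
\end{defin}

There are two main examples. If $\sigma\perp\tau$ means that $\sigma$ and $\tau$ lie in different components of $K$, then $\perp$-maps are \emph{link maps}. If it means that $\sigma\cap\tau=\emptyset$, they are \emph{almost embeddings}.

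\begin{defin}[formal $\perp$-maps]\label{formal}
A \emph{weighted configuration} is a finite set of pairwise $\perp$ points of $K$, each with a weight in $(0,1]$. Points of weight $1$ are called \emph{heavy}. The space $\W(K)$ of weighted configurations is the union of the products $C\sigma_1\times\dots\times C\sigma_n$ over all cliques $\{\sigma_1,\dots,\sigma_n\}$. Thus a point disappears when its weight reaches $0$.

Let $\W^\bullet(K)$ be the space of pairs $(w,t)$, where $w\in\W(K)$ and $t$ is a heavy point of $w$. It is the union of the products $\sigma_1\times C\sigma_2\times\dots\times C\sigma_n$. Both spaces are finite regular cell complexes.

A \emph{formal $\perp$-map} is a continuous map $\varphi:\W^\bullet(K)\to X$ such that
\begin{equation}\label{ineq}
\varphi(w,t)\ne\varphi(w,t')\quad\text{for distinct heavy points $t,t'$ of $w$.}
\end{equation}
Its \emph{underlying map} is $t\mapsto\varphi(\{t\},t)$. We regard a $\perp$-map $f$ as the formal $\perp$-map $\varphi(w,t)=f(t)$.
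\end{defin}

Let $K^{[n]}\subset K^n$ be the space of $n$-tuples of pairwise $\perp$ points. A formal $\perp$-map amounts to a system of $S_n$-equivariant maps $K^{[n]}\to\Conf_n(X)$ that commute with forgetting points up to coherent homotopy. The weights parametrize the homotopies. Constructing such a system is a lifting problem for fibrations, see Remark~\ref{obstructions}.

\begin{thm}\label{main}
Every formal $\perp$-map is homotopic, through formal $\perp$-maps, to a $\perp$-map. Hence a map $K\to X$ is homotopic to a $\perp$-map if and only if it is homotopic to the underlying map of a formal $\perp$-map.
\end{thm}

Maps $f_i:F_i\to X$ can be \emph{pulled apart} if they are homotopic to maps with pairwise disjoint images. The next two corollaries are Theorem~\ref{main} for the two main examples.

\begin{cor}\label{apart}
Let $F_1,\dots,F_m$ be closed surfaces or, more generally, connected finite complexes of dimension at most $2$. Maps $f_i:F_i\to X$ can be pulled apart if and only if there are maps
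$$\varphi_i:F_i\times\prod_{j\ne i}CF_j\to X,\qquad i=1,\dots,m,$$
with the following two properties.
\begin{enumerate}
\item At the cone points of the $CF_j$, the map $\varphi_i$ is homotopic to $f_i$.
\item For $i\ne j$, the maps $\varphi_i$ and $\varphi_j$ have no coincidences on $F_i\times F_j\times\prod_{k\ne i,j}CF_k$.
\end{enumerate}
\end{cor}

\begin{cor}\label{almost}
A finite $2$-complex almost embeds in $X$, for instance in $\R^4$, if and only if it admits a formal almost embedding in $X$.
\end{cor}

Since the criterion is homotopy-theoretic, it can be transferred between manifolds.

\begin{cor}\label{contractible}
Suppose that $X$ is open in a $4$-manifold $X'$ and that the inclusion is a homotopy equivalence. Then every $\perp$-map to $X'$ is homotopic to a $\perp$-map to $X$. In particular, a $2$-complex that almost embeds in some contractible smooth $4$-manifold almost embeds in $\R^4$.
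\end{cor}

The last result limits how far the criterion can be simplified.

\begin{thm}\label{limits}\
\begin{enumerate}
\item There are seven maps of $S^2$ to $\mathbb{CP}^2\#7\overline{\mathbb{CP}}{}^2$ whose pairwise intersection numbers vanish and which cannot be pulled apart.
\item There is a compact simply connected $4$-manifold $X$ for which no algorithm decides, given a finite connected $2$-complex $P$ and maps of $S^2$, $S^2$ and $P$ to $X$, whether the three maps can be pulled apart.
\end{enumerate}
\end{thm}

\begin{remark}[The obstructions]\label{obstructions}
Suppose that $\varphi$ is defined on configurations of fewer than $n$ points, $n\ge2$. An extension to configurations of $n$ points is a section of a fibration over $K^{[n]}/S_n$. The fiber $\mathcal F_n$ is the total homotopy fiber of the $n$-cube $S\mapsto\Conf_S(X)$. Equivalently, it is the total homotopy fiber of the cube obtained by deleting subsets of $n-1$ points from $X$. By Proposition~\ref{BM} it is $(2n-2)$-connected.

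The base has dimension at most $2n$. So there is a single obstruction, and it lies in the group $H^{2n}(K^{[n]}/S_n;\pi_{2n-1}\mathcal F_n)$ with local coefficients. For $n=2$ this is the usual count of double points. Theorem~\ref{main} says that there are no further obstructions once this finite sequence has been killed by suitable choices of extensions.
\end{remark}

\begin{remark}[Earlier work on pulling apart]
The first secondary obstruction is Matsumoto's triple product \cite{Ma}. Schneiderman and Teichner \cite{ST} proved that $m$ spheres can be pulled apart if and only if, after a homotopy, they support a non-repeating Whitney tower of order $m-1$. Their obstructions to raising the order depend on the chosen tower. This dependence is worked out in \cite{ST} in low orders and in special cases, and the general obstruction theory is left as a conjecture. Corollary~\ref{apart} gives a criterion for all $m$ and all fundamental groups that does not refer to Whitney discs.

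The data in Corollary~\ref{apart} are a coherent version of Koschorke's map. They model the multilinear stage of the Goodwillie--Weiss tower for link maps, see \cite{Mu,CKKS}.
\end{remark}

\begin{remark}[Earlier work on $2$-complexes]
By the theorem of van Kampen, Shapiro and Wu, configurations of two points decide whether an $n$-complex embeds in $\R^{2n}$ for $n\ne2$. For $n=2$ this fails for embeddings \cite{FKT} and for almost embeddings \cite{AMSW}. Arone and Krushkal \cite{AK} introduced the higher obstructions that come from coherent maps of configuration spaces, and related the first of them to Whitney discs. These give necessary conditions. To our knowledge, the sufficiency in Corollary~\ref{almost} is new.
\end{remark}

\begin{remark}[The method and its scope]
We study cubes of complements with the higher Blakers--Massey theorem, following Goodwillie and Weiss \cite{GW}. In codimension two their estimates do not improve with the size of the cube. Our main point is that the resulting defect in $\pi_2$ is generated by local classes, each of which is killed by one Casson finger move \cite{Cas} between simplices that are allowed to meet. A realization theorem in the same spirit, for knots in $3$-manifolds, is due to Kosanovi\'c \cite{Kos}.

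The finger moves create new intersections, so the method does not produce embeddings. We also do not compare our obstructions term by term with those of \cite{ST}.
\end{remark}

\medskip
{\bf The paper is organized as follows.} Section~\ref{complement} introduces the formal complement of a $\perp$-map. Section~\ref{cubes} studies cubes of ordinary complements. Section~\ref{comparison} compares the two kinds of complement. Theorem~\ref{main} and Corollary~\ref{contractible} are proved in Section~\ref{proofmain}, and Theorem~\ref{limits} in Section~\ref{examples}.

\section{The formal complement}\label{complement}

We first record a homotopy extension property.

\begin{prop}\label{extension}
Let $\varphi$ be a formal $\perp$-map and let $\mathcal V\subset\W^\bullet(K)$ be a subcomplex. Suppose that a homotopy of $\varphi|_{\mathcal V}$ preserves \eqref{ineq} whenever $(w,t)$ and $(w,t')$ both lie in $\mathcal V$. Then it extends to a homotopy of $\varphi$ through formal $\perp$-maps.
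\end{prop}

\begin{proof}
We use induction over the closed cells $e$ of $\W(K)$. Over $e$ there is one copy of $e$ in $\W^\bullet(K)$ for each heavy point of a configuration interior to $e$. Let $S$ be the set of these copies, and let $S'\subset S$ consist of those contained in $\mathcal V$.

We are given a map $(e\times0)\cup(\p e\times[0,1])\to\Conf_S(X)$ and a compatible map $e\times[0,1]\to\Conf_{S'}(X)$. The projection $\Conf_S(X)\to\Conf_{S'}(X)$ is a fibration, so the first map extends to a lift of the second.
\end{proof}

Formal $\perp$-maps depend only on the relation $\perp$ between points. We may therefore subdivide, declaring two new simplices to be $\perp$ when all their points are. This holds as soon as one pair of interior points is $\perp$.

\begin{defin}[generic maps]
Let $N$ be a complex with a disjointness relation. A $\perp$-map $A:N\to X$ is \emph{generic} if
\begin{enumerate}
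\item $A$ is a smooth embedding on each simplex;
\item the only multiple points of $A$ are finitely many transverse double points, whose preimages are interior points of triangles;
\item no two points of one simplex are $\perp$.
\end{enumerate}
\end{defin}

The set $\{(t,t'):t\perp t'\}$ is compact, so small perturbations of $\perp$-maps are $\perp$-maps. By general position, every $\perp$-map becomes generic after a small perturbation and a subdivision. Condition (3) holds in every subdivision of the barycentric subdivision.

\emph{Until the end of Section~\ref{comparison} we fix a generic $\perp$-map $A:N\to X$.}

\begin{defin}[complement and formal complement]
For a subcomplex $L\subset N$, put
\begin{gather*}
E(L)=X\sm A(L),\\
\Phi(L)=\{\psi:\W(L)\to X\mid \psi(w)\ne A(t)\text{ for every heavy point $t$ of }w\}.
\end{gather*}
Both spaces depend contravariantly on $L$, and constant maps give a natural inclusion $E(L)\subset\Phi(L)$. Put $C=E(N)$. This space is connected, and we fix a base point $x_0\in C$.

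If $V$ is a set of maximal simplices of $L$, then $L\sm V$ denotes the subcomplex obtained by deleting their interiors. A \emph{clique complex} is the union of the simplices of a clique.
\end{defin}

A cube of spaces is \emph{$k$-cartesian} if the map from its initial vertex to the homotopy limit of the other vertices is $k$-connected. It is \emph{cartesian} if this map is an equivalence. The notion of a \emph{$k$-cocartesian} cube is dual.

\begin{prop}\label{Phi}\
\begin{enumerate}
\item If $L$ is a clique complex, then $E(L)\to\Phi(L)$ is an equivalence.
\item If a set $U$ of maximal simplices of $L$ is not a clique, then the cube $V\mapsto\Phi(L\sm V)$, $V\subset U$, is cartesian.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $L=\sigma_1\sqcup\dots\sqcup\sigma_n$. By genericity, $\W(L)=\prod C\sigma_i$, and the $A(\sigma_i)$ are disjoint smoothly embedded simplices. Choose vertices $v_i\in\sigma_i$ and put $Y=X\sm\{A(v_1),\dots,A(v_n)\}$. The inclusion $E(L)\to Y$ is an equivalence.

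Choose disjoint open balls $O_i\supset A(\sigma_i)$. Since $\sigma_i$ is contractible, there is a continuous family of diffeomorphisms $h_i(t)$, $t\in\sigma_i$, supported in $O_i$, with $h_i(t)(A(t))=A(v_i)$ and $h_i(v_i)=\mathrm{id}$. Extend the family to $C\sigma_i$ by a retraction $C\sigma_i\to\sigma_i$.

Applying $h_1(y_1)\cdots h_n(y_n)$ to $\psi(y_1,\dots,y_n)$ identifies $\Phi(L)$ with the space of maps $\prod C\sigma_i\to X$ that avoid $A(v_i)$ whenever $y_i\in\sigma_i$. Now contract each $C\sigma_i$ to $v_i$, keeping $\sigma_i$ inside itself. This shows that evaluation at $(v_1,\dots,v_n)$ is an equivalence $\Phi(L)\to Y$. Its restriction to $E(L)$ is the inclusion, and (1) follows.

(2) The space $\Phi(\mathcal U)$ can be defined in the same way for any subcomplex $\mathcal U$ of $\W(L)$. Extending $\psi$ over one more cell means extending a section of a fiber bundle, whose fiber is $X$ with finitely many points removed. So the restriction maps between these spaces are fibrations, and unions of subcomplexes give pullbacks.

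No weighted configuration has points in the interiors of all the simplices of $U$. Hence $\W(L)$ is the union of the $\W(L\sm\sigma)$, $\sigma\in U$. The intersections of these subcomplexes are the $\W(L\sm V)$, which proves (2).
\end{proof}

\section{Cubes of complements}\label{cubes}

We use the following form of the Blakers--Massey theorem \cite[Theorem 2.5]{Go}. Let $\mathcal X$ be a cube indexed by the subsets of $U$. Suppose that for each nonempty $T\subset U$ the face $\{\mathcal X(V)\}_{V\subset T}$ is $k(T)$-cocartesian, where $k$ is monotone in $T$. Then $\mathcal X$ is $k$-cartesian, where $k$ is the minimum of $1-|U|+\sum_\alpha k(T_\alpha)$ over the partitions $\{T_\alpha\}$ of $U$.

\begin{prop}\label{BM}
Let $U$ be a nonempty set of maximal simplices of a subcomplex $L\subset N$. The cube $V\mapsto E(L\sm V)$, $V\subset U$, is $\bigl(1+\sum_{\sigma\in U}(2-\dim\sigma)\bigr)$-cartesian.
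\end{prop}

\begin{proof}
Fix a nonempty $T\subset U$. Put $Y=E(L\sm T)$ and $Q_\sigma=A(\sigma)\cap Y$ for $\sigma\in T$. Each $Q_\sigma$ is a submanifold of dimension $\dim\sigma$ and is closed in $Y$.

The spaces $E(L\sm V)$, $V\subsetneq T$, are the intersections of the open sets $Y\sm Q_\sigma$. Their homotopy colimit is therefore equivalent to their union $Y\sm\bigcap_{\sigma\in T}Q_\sigma$. By general position, the inclusion of this union in $Y$ is
\begin{itemize}
\item $(3-\dim\sigma)$-connected if $T=\{\sigma\}$;
\item $3$-connected if $T$ consists of two triangles, since the intersection is then finite;
\item an equality in all other cases.
\end{itemize}
So we can take $k(T)=\sum_{\sigma\in T}(3-\dim\sigma)$, and every partition gives the stated number.
\end{proof}

\begin{defin}[finger balls]
Let $\tau\ne\tau'$ be triangles of $N$ that are not $\perp$. Take an embedded arc joining interior points of $A(\tau)$ and $A(\tau')$ that are not double points, and otherwise missing $A(N)$. A \emph{finger ball} for $\{\tau,\tau'\}$ is a thin open ball neighborhood $B$ of such an arc. We identify $B$ with $\R^4$ so that $B\cap A(N)$ consists of two parallel planes $D\subset A(\tau)$ and $D'\subset A(\tau')$, and the arc is a straight segment. Put $E_B(L)=B\sm A(L)$.
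\end{defin}

Let $Z$ be the total homotopy fiber of the square $V\mapsto E(N\sm V)$, $V\subset\{\tau,\tau'\}$. Let $Z_B$ be the same space for $E_B$. Here and below, a class based at a point of $B\cap C$ is moved to $x_0$ along an arbitrary path in $C$.

\begin{prop}\label{BL}
The group $\pi_1Z$ is generated by elements of the images of the groups $\pi_1Z_B$. The generators can be chosen so that each is carried by the finger ball of any arc in a certain homotopy class.
\end{prop}

\begin{proof}
Put $Y=E(N\sm\tau)$ and $Y'=E(N\sm\tau')$. Then $Y\cap Y'=C$, and $Y\cup Y'$ is $E(N\sm\{\tau,\tau'\})$ with finitely many points removed. Putting these points back is a $3$-connected map. Hence the triad group $\pi_3(Y\cup Y';Y,Y')$ maps onto $\pi_1Z$.

The open sets $Y$, $Y'$, $C$ are connected, and the pairs $(Y,C)$ and $(Y',C)$ are $1$-connected. In this situation the theorem of Brown and Loday \cite{BL} states that the generalized Whitehead product induces an isomorphism
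$$\pi_2(Y,C)\otimes\pi_2(Y',C)\cong\pi_3(Y\cup Y';Y,Y').$$
The left side is the non-abelian tensor product. It is generated by symbols $a\otimes b$, subject to
$$aa'\otimes b=({}^aa'\otimes{}^ab)(a\otimes b),\qquad a\otimes bb'=(a\otimes b)({}^ba\otimes{}^bb'),$$
where $a$ and $b$ act through their boundaries in $\pi_1C$.

By transversality, $\pi_2(Y,C)$ is generated by meridian discs of $A(\tau)$ joined to $x_0$ by paths in $C$. This set of generators is closed under inverses and under the action of $\pi_1C$. The same holds for $\pi_2(Y',C)$ and $\tau'$. By the relations and induction on word length, the tensor product is generated by the symbols $a\otimes b$ in which both $a$ and $b$ are such meridian discs.

The two paths of such a pair join to give a path from $A(\tau)$ to $A(\tau')$. Take an embedded arc homotopic to it, and let $B$ be its finger ball. After a change of base point, both $a$ and $b$ come from $B$. By naturality, so does their Whitehead product.
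\end{proof}

\section{Comparison of the two complements}\label{comparison}

\begin{defin}[finger classes]\label{fingerclass}
Let $B$ be a finger ball for $\{\tau,\tau'\}$. Let $d\subset\tau$ and $d'\subset\tau'$ be the closed discs, in the interiors of these triangles, whose interiors are mapped to $D$ and $D'$. Since $\tau$ and $\tau'$ are not $\perp$, no configuration has a point in $d$ and a point in $d'$. So there is a continuous function $\lambda:\W(N)\to[0,1]$ that equals $0$ on configurations with a heavy point in $d$, and $1$ on configurations with a heavy point in $d'$. Define
\begin{equation}\label{j}
j:(B\sm D)\times(B\sm D')\to\Phi(N),\qquad j(x,x')(w)=(1-\lambda(w))x+\lambda(w)x'.
\end{equation}
The values of $j(x,x')$ lie in $B$, and $A(t)\in B$ only for $t\in d\cup d'$. Hence $j(x,x')$ does belong to $\Phi(N)$.

On the diagonal $B\sm(D\cup D')$, the map $j$ is the inclusion into $C$. A \emph{finger class} carried by $B$ is an element of $\pi_2(\Phi(N),C)$ that comes under $j$ from
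$$\pi_2\bigl((B\sm D)\times(B\sm D'),\,B\sm(D\cup D')\bigr).$$
\end{defin}

\begin{thm}\label{key}
The inclusion $C\to\Phi(N)$ is $1$-connected. Every element of $\pi_2(\Phi(N),C)$ is a product of finger classes carried by pairwise disjoint finger balls. If $A$ is the restriction of a generic map of a larger complex, the balls can be chosen to meet its image only in their planes $D$ and $D'$.
\end{thm}

\begin{proof}
By a \emph{family} we mean a set $\K$ of subcomplexes of $N$ that contains $\emptyset$ and is closed under passing to subcomplexes. For a contravariant functor $F$ of subcomplexes, put $F[\K]=\holim_{L\in\K}F(L)$. We use three standard properties of homotopy limits.
\begin{enumerate}
\item[(a)] If $\K$ has a largest element $L$, then $F[\K]\simeq F(L)$.
\item[(b)] $F[\K_1\cup\K_2]$ is the homotopy pullback of $F[\K_1]\to F[\K_1\cap\K_2]\leftarrow F[\K_2]$.
\item[(c)] Suppose that $L\notin\K$ and that all proper subcomplexes of $L$ are in $\K$. Let $U$ be the set of all maximal simplices of $L$. Then $F[\K\cup\{L\}]\to F[\K]$ is a homotopy base change of
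$$F(L)\to\holim_{\emptyset\ne V\subset U}F(L\sm V).$$
\end{enumerate}
Property (c) follows from (a) and (b), because each proper subcomplex of $L$ lies in some $L\sm\sigma$ with $\sigma\in U$. Any inclusion of families is a sequence of steps as in (c).

\smallskip
{\bf Step 1: a model for $\Phi(N)$.} Let $\K_0$ be the family of subcomplexes that are contained in clique complexes. If $L\notin\K_0$, its maximal simplices do not form a clique. By (c) and Proposition~\ref{Phi}(2),
\begin{equation}\label{PhiK}
\Phi(N)\to\Phi[\K]\quad\text{is an equivalence for every }\K\supset\K_0.
\end{equation}

Each $L\in\K_0$ lies in a smallest clique complex. Indeed, let $L\subset\sigma_1\sqcup\dots\sqcup\sigma_n$. By genericity, two vertices of $L$ lie in the same $\sigma_i$ exactly when they are not $\perp$. This partition of the vertices depends only on $L$, and its classes span the smallest clique complex containing $L$.

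So the clique complexes are homotopy cofinal in $\K_0$. By Proposition~\ref{Phi}(1), the map $E[\K_0]\to\Phi[\K_0]$ is an equivalence. With \eqref{PhiK}, this identifies $C\to\Phi(N)$ with $C\to E[\K_0]$.

\smallskip
{\bf Step 2: connectivity.} By (c) and Proposition~\ref{BM}, the map $E[\K\cup\{L\}]\to E[\K]$ is always $1$-connected. It is $2$-connected if $L$ has a maximal simplex of dimension less than $2$. In particular, $C\to E[\K]$ is $1$-connected for every family $\K$, and this proves the first assertion.

Let $G(\K)$ be the homotopy fiber of $C\to E[\K]$. It is connected, and $\pi_1G(\K)=\pi_2(E[\K],C)$.

\smallskip
{\bf Step 3: reduction to pairs of triangles.} Let $p=\{\tau,\tau'\}$ run over the pairs of distinct triangles that are not $\perp$. Let $\K_p$ be the family of subcomplexes that do not contain both $\tau$ and $\tau'$. Put $\K'=\bigcap_p\K_p$. Then $\K_0\subset\K'$.

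If $L\in\K'$ and all maximal simplices of $L$ are triangles, they form a clique, so $L\in\K_0$. Hence every $L\in\K'\sm\K_0$ has a maximal simplex of dimension less than $2$. By Step 2, the map $E[\K']\to E[\K_0]$ is $2$-connected. So $\pi_1G(\K')\to\pi_1G(\K_0)$ is onto.

For any two families, (b) shows that $G(\K_1\cup\K_2)$ is the homotopy pullback of
$$G(\K_1)\to G(\K_1\cap\K_2)\leftarrow G(\K_2).$$
This pullback is connected by Step 2. Therefore $\pi_1G(\K_1\cap\K_2)$ is the product of the images of $\pi_1G(\K_1)$ and $\pi_1G(\K_2)$. By induction, the images of the groups $\pi_1G(\K_p)$ generate $\pi_1G(\K')$. Hence they also generate $\pi_1G(\K_0)=\pi_2(\Phi(N),C)$.

\smallskip
{\bf Step 4: the generators are finger classes.} The family $\K_p$ consists of the subcomplexes of $N\sm\tau$ and those of $N\sm\tau'$. By (a) and (b), $G(\K_p)$ is the space $Z$ of Proposition~\ref{BL}. So $\pi_2(E[\K_p],C)$ is generated by elements that come from the groups $\pi_2(E_B[\K_p],E_B(N))$.

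For a finger ball $B$, put
$$\Phi_B(L)=\bigl(B\sm A(L\cap\tau)\bigr)\times\bigl(B\sm A(L\cap\tau')\bigr).$$
Formula \eqref{j} defines a natural map $\Phi_B(L)\to\Phi(L)$, and the diagonal defines a natural map $E_B(L)\to\Phi_B(L)$. We obtain a commutative diagram
$$\begin{array}{ccccc}
E_B[\K_p]&\longrightarrow&\Phi_B[\K_p]&\longleftarrow&\Phi_B(N)\\
\downarrow&&\downarrow&&\downarrow{\scriptstyle j}\\
E[\K_p]&\longrightarrow&\Phi[\K_p]&\longleftarrow&\Phi(N),
\end{array}$$
whose top row lies under $E_B(N)$ and whose bottom row lies under $C$.

The lower right arrow is an equivalence by \eqref{PhiK}. The upper right arrow is an equivalence because the square $V\mapsto\Phi_B(N\sm V)$, $V\subset p$, is the product of the two maps $B\sm D\to B$ and $B\sm D'\to B$, and so is cartesian. The bottom row is compatible, by restriction to $\K_0$, with the identification of Step 1. Hence our generators are sent to finger classes.

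A given element is a product of finitely many of these generators and their inverses. By Proposition~\ref{BL} we may choose their arcs freely within their homotopy classes. In a $4$-manifold, arcs in general position are disjoint from each other and, away from their ends, from any given $2$-complex. Thin balls around such arcs have the required properties.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We use induction on the number of simplices of $K$. There is nothing to prove for $K=\emptyset$. Let $\varphi$ be a formal $\perp$-map and let $\sigma$ be a maximal simplex. Put $K'=K\sm\sigma$, and let $N\subset K'$ be the subcomplex of all simplices $\tau$ with $\tau\perp\sigma$. Then
$$\W(K)=\W(K')\cup\bigl(C\sigma\times\W(N)\bigr),$$
and the two parts intersect in $C\p\sigma\times\W(N)$.

\smallskip
{\bf Step 1: making $\varphi$ genuine on $K'$.} By the induction hypothesis and Proposition~\ref{extension}, we may assume that $\varphi$ restricts on $\W^\bullet(K')$ to a $\perp$-map $A:K'\to X$. After a further small homotopy, $A$ is generic for some subdivision of $K'$.

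The cone $C\sigma$ deformation retracts onto $C\p\sigma$. Composing $\varphi$ with this deformation gives a homotopy on $C\sigma\times\W^\bullet(N)$ that is constant on $C\p\sigma\times\W^\bullet(N)$. It preserves \eqref{ineq} for points of $N$. Extend it by the constant homotopy on $\W^\bullet(K')$, and then by Proposition~\ref{extension}. We have now arranged that
$$\varphi(w,t)=A(t)\quad\text{for all }(w,t)\in\W^\bullet(K)\text{ with }t\in K'.$$

What remains of $\varphi$ is its restriction to $\sigma\times\W(N)$. This is a map
$$g:(\sigma,\p\sigma)\to(\Phi(N),C),\qquad g|_{\p\sigma}=A|_{\p\sigma},$$
where $\Phi(N)$ and $C$ are formed using $A|_N$. Conversely, every such pair $(A,g)$ defines a formal $\perp$-map, and a homotopy of pairs defines a homotopy of formal $\perp$-maps. If $g(\sigma)\subset C$, the formal map is the $\perp$-map $A\cup g$.

If $\dim\sigma\le1$, Theorem~\ref{key} allows us to deform $g$ into $C$ relative to $\p\sigma$, and we are done. Assume from now on that $\dim\sigma=2$.

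\smallskip
{\bf Step 2: localizing the obstruction.} By Theorem~\ref{key}, after a homotopy relative to $\p\sigma$, there are disjoint discs $\Delta_1,\dots,\Delta_k$ in the interior of $\sigma$ and disjoint finger balls $B_1,\dots,B_k$ with the following properties.
\begin{itemize}
\item Each $B_i$ meets $A(K')$ only in its two planes.
\item On $\sigma_0=\sigma\sm\bigcup\operatorname{int}\Delta_i$, the map $g$ is a piecewise smooth map to $C$.
\item On $\Delta_i$, the map $g$ factors through the map \eqref{j} of $B_i$, with $\p\Delta_i$ going to the diagonal.
\end{itemize}

\smallskip
{\bf Step 3: removing one disc.} Fix $i$ and drop it from the notation. Then $g|_\Delta=j\circ(g_1,g_2)$, where
$$g_1:\Delta\to B\sm D,\qquad g_2:\Delta\to B\sm D',\qquad g_1=g_2\text{ on }\p\Delta.$$

Perturb the core arc of $B$ so that it misses the $2$-dimensional compact set $g(\sigma_0)$. Perform a finger move that pushes $D$ along this arc and through $D'$. It has the form $D_u=h_u(D)$, $u\in[0,1]$, where $h_u$ is a compactly supported isotopy of $B$ whose support misses $g(\sigma_0)$.

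Let $A_u$ equal $h_u\circ A$ on the disc $d$ and equal $A$ elsewhere. The only new intersections are between $\tau$ and $\tau'$. These triangles are not $\perp$, so every $A_u$ is a $\perp$-map. Let $g_u$ equal $j\circ(h_ug_1,g_2)$ on $\Delta$ and equal $g$ elsewhere. It is continuous, because $h_u$ fixes $g(\p\Delta)$.

The map $g_u$ takes values in the formal complement of $A_u|_N$. On $\Delta$ this holds because $h_ug_1$ avoids $D_u$. On $\sigma_0$ it holds by the choice of the support. On the other discs it holds because the balls are disjoint. Thus $(A_u,g_u)$ is a homotopy of formal $\perp$-maps.

Write $\widetilde D=h_1(D)$ for the plane after the move. The group $\pi_1(B\sm(D\cup D'))$ is free on the two meridians, and the finger move adds the relation that they commute \cite{Cas}. Hence $\pi_1(B\sm(\widetilde D\cup D'))=\Z^2$. On the other hand, each of $B\sm\widetilde D$ and $B\sm D'$ is equivalent to a circle. So the diagonal map
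$$B\sm(\widetilde D\cup D')\to(B\sm\widetilde D)\times(B\sm D')\simeq S^1\times S^1$$
is an isomorphism on $\pi_1$, and its target has $\pi_2=0$. It is therefore $2$-connected. We can deform $(h_1g_1,g_2)$ into the diagonal relative to $\p\Delta$. After this, $\Delta$ is mapped to the ordinary complement of the new $A(N)$.

Add $\Delta$ to $\sigma_0$, make $g$ piecewise smooth there, and repeat Step 3 for the other discs. At the end $g(\sigma)\subset C$. This completes the induction. \qed

\begin{proof}[Proof of Corollary~\ref{contractible}]
Remove the same finite subset of $X$ from $X$ and from $X'$. The inclusion remains an isomorphism on $\pi_1$ and, by excision, on homology with local coefficients. So it remains an equivalence. By induction on $|S|$, using the fibrations that forget one point, every map $\Conf_S(X)\to\Conf_S(X')$ is an equivalence.

Regard a $\perp$-map to $X'$ as a formal one. Over each cell of $\W(K)$ in turn, deform it into $\Conf_S(X)$ relative to the boundary of the cell, and extend the deformation by Proposition~\ref{extension}. The result is a formal $\perp$-map to $X$, and Theorem~\ref{main} applies. For the last assertion, take $X$ to be an open ball.
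\end{proof}

\section{Proof of Theorem~\ref{limits}}\label{examples}

Both parts use triple cup products, as in Matsumoto's invariant \cite{Ma}. In this section $X$ is compact and oriented. Let $z_1,\dots,z_m$ be disjoint generic immersions of closed connected oriented surfaces in the interior of $X$. Let $U_i$ be disjoint regular neighborhoods of their images, and put $Y=X\sm\bigcup\operatorname{int}U_i$. For $u,u',u''\in H^1(Y)$, with coefficients in $\Z$ or $\Z/2$, we have
\begin{equation}\label{stokes}
\langle uu'u'',\p X\rangle=\sum_i\langle uu'u'',\p U_i\rangle.
\end{equation}

For $x\in H^1(\p U_i)$, the coboundary of $x$ in $H^2(U_i,\p U_i)\cong H_2(U_i)$ is $\pm x(\mu_i)[z_i]$, where $\mu_i$ is the meridian. So $x$ extends over $U_i$ if and only if $x(\mu_i)=0$. If $u$ and $u'$ extend over $U_i$, then
\begin{equation}\label{twoextend}
\langle uu'x,\p U_i\rangle=\pm x(\mu_i)\langle uu',z_i\rangle.
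\end{equation}
This number vanishes when $z_i$ is an immersed sphere.

\smallskip
{\bf Part (1).} Let $h$ and $e_p$ be the standard basis of $H_2(\mathbb{CP}^2\#7\overline{\mathbb{CP}}{}^2)$, with $p$ running over the seven points of the Fano plane. For each of its seven lines $\ell$, take a sphere in the class
$$a_\ell=h-\sum_{p\in\ell}e_p.$$
Then $a_\ell\cdot a_{\ell'}=0$ for $\ell\ne\ell'$, and $a_\ell^2=-2$. Ruberman and Starkston \cite{RS} obstructed the realization of the Fano plane by embedded spheres. Here self-intersections are allowed.

Suppose that the spheres have been pulled apart. We may take them to be generic immersions. We use coefficients in $\Z/2$ and first compute the triple product on $\p U_\ell$.

Since $a_\ell^2=-2$, the meridian generates a direct summand $\Z/2$ of $H_1(\p U_\ell;\Z)$. Choose a class $x$ with $x(\mu_\ell)=1$. It does not lift to $\Z/4$, so $x^2\ne0$. A class $u$ that extends over $U_\ell$ is integral, so $u^2=0$. On an orientable $3$-manifold $ux^2=u^2x$, hence $ux^2=0$. Every class has the form $u$ or $x+u$, so Poincar\'e duality forces $x^3\ne0$. Together with \eqref{twoextend}, this gives
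$$\langle uu'u'',\p U_\ell\rangle=u(\mu_\ell)\,u'(\mu_\ell)\,u''(\mu_\ell)$$
for all classes $u,u',u''$.

For each point $p$, the class $\sum_{\ell\not\ni p}a_\ell=4h-2\sum_{p'\ne p}e_{p'}$ is even. By the exact sequence of the pair $(X,Y)$, there is $u_p\in H^1(Y;\Z/2)$ with $u_p(\mu_\ell)=1$ exactly when $p\notin\ell$. Take three points $p,p',p''$ that are not collinear. Exactly one line misses all three. So \eqref{stokes} for $u_p,u_{p'},u_{p''}$ reads $0=1$, a contradiction.

\smallskip
{\bf Part (2).} By \cite{CKMVW}, no algorithm decides whether a system
\begin{equation}\label{system}
\sum_{1\le i<j\le r}c^q_{ij}(x_iy_j-x_jy_i)=b_q,\qquad q=1,\dots,s,
\end{equation}
with given integer coefficients has an integer solution $(x_i,y_i)$.

Let $X$ be obtained from the $4$-ball by attaching $0$-framed $2$-handles along the Borromean rings, and let $e_1,e_2,e_3\in H_2(X)$ be the classes of the handles. Then $\p X=T^3$, and $H_2(\p X)\to H_2(X)$ is an isomorphism.

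Let $P$ be the presentation complex with generators $g_1,\dots,g_r$ and relators $\prod_{i<j}[g_i,g_j]^{c^q_{ij}}$. Its $2$-cells form a basis $p_1,\dots,p_s$ of $H_2(P)$. If $u,u'\in H^1(P)$ take the values $x_i,y_i$ on $g_i$, then $\langle uu',p_q\rangle$ is the left side of \eqref{system}.

Since $X$ is simply connected and $H_1(P)$ is free, maps $P\to X$ are classified up to homotopy by their effect on $H_2$. Take the map with $p_q\mapsto b_qe_3$, together with spheres in the classes $e_1$ and $e_2$. These data can be constructed algorithmically from the system. We show that the three maps can be pulled apart if and only if \eqref{system} has a solution.

The first two rings bound disjoint discs in the $4$-ball. The third bounds a punctured torus in the complement of the first two in $S^3$. Capping with the cores of the handles gives two spheres and a torus, pairwise disjoint, in the classes $e_1,e_2,e_3$. A solution of \eqref{system} defines a map of $P$ to the torus with degree $b_q$ on $p_q$. This pulls the three maps apart.

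Conversely, suppose that the maps have disjoint images. Let $z_1,z_2$ be the two spheres, made generic, and choose $U_1,U_2$ disjoint from the image of $P$. For $i=1,2$, a homology from $z_i$ to a cycle in $\p X$ is dual to a class $u_i\in H^1(X\sm\operatorname{int}U_i;\Z)$. We normalize it by $u_i(\mu_i)=1$. Its restriction to $\p X$ is dual to $\pm e_i$.

Fix $q$ and represent $p_q$ by a map of a connected surface to $P$. Approximate the composite map to $X$ by a generic immersion $z_3$, and define $u_3$ in the same way. Its restriction to $\p X$ is dual to $\pm b_qe_3$.

The triple product of $T^3$ is unimodular, so the left side of \eqref{stokes} for $u_1,u_2,u_3$ is $\pm b_q$. By \eqref{twoextend}, the two spheres contribute nothing to the right side, and $z_3$ contributes $\pm\langle u_1u_2,p_q\rangle$. The signs depend only on orientation conventions and not on $q$. Hence the pullbacks of $\pm u_1$ and $u_2$ to $P$ give a solution of \eqref{system}. \qed

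\end{document}
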